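\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}

\begin{document}

\title[Regularization of rational surface maps]{Regularization of rational surface maps of maximal topological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a complex projective surface with dynamical degree $\la>1$ and topological degree $\la^2$. We show that if the degree of $f^n$ is $O(\la^n)$, then $f$ is birationally conjugate to an endomorphism of a normal projective surface or to a finite quotient of a monomial map.

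We then classify all endomorphisms of normal affine surfaces with topological degree $\la^2$, which confirms a conjecture of Abboud.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$. Let $f$ be a dominant rational self-map of a smooth projective surface $X$, and let $H$ be a very ample divisor. Put $\deg f^n=(f^{n*}H\cdot H)$ and $\la_1=\lim(\deg f^n)^{1/n}$, and let $\la_2$ be the topological degree of $f$. One always has $\la_2\le\la_1^2$. Our main result concerns the case of equality.

\begin{thm}\label{main}
Suppose that $\la_2=\la_1^2>1$ and $\deg f^n=O(\la_1^n)$. Then $f$ is birationally conjugate to one of the following:
\begin{enumerate}
\item[(i)] an endomorphism of a normal projective surface, whose second iterate is polarized;
\item[(ii)] an endomorphism of the quotient of $\G_m^2$ by a finite group of automorphisms, which lifts to a monomial map $(x,y)\mapsto(\alpha x^ay^b,\beta x^cy^d)$.
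\end{enumerate}
\end{thm}

Case (ii) cannot be omitted. The map $(x^2y^{-1},xy^2)$ satisfies the hypotheses with $\la_1=\sqrt5$, and it cannot be made algebraically stable \cite{Fa03}. Neither can the growth condition be omitted: the map $(x^2,xy^2)$ has $\la_1=2$ and $\la_2=4$, but $\deg f^n\asymp n2^n$.

\medskip

Favre and Jonsson \cite{FJ11} proved that a polynomial endomorphism of $\A^2$ with $\la_2=\la_1^2>1$ either preserves a fibration or extends to a compactification with quotient singularities. Abboud extended their theory of the case $\la_2<\la_1^2$ to normal affine surfaces \cite{Ab}. His method does not apply when $\la_2=\la_1^2$. He conjectured in \cite[Chapter 1]{Ab} that their classification persists, the only exceptions being equivariant quotients of monomial maps. We prove this conjecture.

\begin{thm}\label{affine}
Let $f$ be a dominant endomorphism of a normal affine surface $U$ with $\la_2=\la_1^2>1$. Then one of the following holds.
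\begin{enumerate}
\item There are a dominant rational map $\pi$ from $U$ to a curve $B$ and a self-map $g$ of $B$ such that $\pi\circ f=g\circ\pi$.
\item The map $f$ extends to an endomorphism of a normal projective surface $\bar X\supset U$ which has only quotient singularities along $\bar X\setminus U$.
\item The surface $U$ is a finite quotient of $\G_m^2$, and $f$ lifts to a monomial map.
\end{enumerate}
If $\deg f^n=O(\la_1^n)$, then $f$ is finite and {\rm(2)} or {\rm(3)} holds.
\end{thm}

Theorem \ref{main} is a noninvertible counterpart of the fact that a birational surface map with bounded degrees is conjugate to an automorphism; see \cite{DF}. The degree growth of maps with $\la_2<\la_1^2$ was determined by Boucksom, Favre and Jonsson \cite{BFJ}. Endomorphisms of singular surfaces, which occur in (i), were studied by Wahl \cite{Wa}, Favre \cite{Fa10} and Nakayama \cite{Na}. Gignac and Ruggiero \cite{GR} treated the local problem for germs at normal surface singularities. To our knowledge, Theorem \ref{main} was known for polynomial maps of the plane but not for general rational maps. Outside the affine setting, we say nothing here about maps for which $\deg f^n/\la_1^n$ is unbounded.

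\medskip

We use valuative techniques, as does Xie's work on Zariski dense orbits in the affine plane \cite{Xie}, which builds on \cite{FJ04,FJ11}. There one uses valuations at infinity to find an invariant component of the boundary, and intersection numbers at infinity to limit the curves that can occur in the dynamics. A rational map has no line at infinity, so our first task is to construct one.

The growth condition gives a nef class $\theta$ with $\theta^2>0$ and $f^*\theta=\la_1\theta$. We weight each prime divisor $E$ over $X$ by the product of its log discrepancy and its $\theta$-degree. The exceptional divisors have finite total weight, whereas the weight cannot decay along an orbit. It follows that, on a suitable model, the set of curves outside some curve $N$ is totally invariant. If $N$ is negative definite, we contract it and obtain (i). Otherwise $N$ plays the role of the boundary at infinity, and there are two cases.

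If its dual graph is a tree, then $f$ does not expand a natural metric on the valuations over $N$, an idea that we borrow from \cite{GR}. A fixed point of this action yields a totally invariant divisor. Removing such divisors from $N$ makes it negative definite.

If its dual graph contains a cycle, then $f$ preserves a logarithmic $2$-form up to a constant. This forces $f$ to be unramified in codimension one away from $N$, and an Euler characteristic computation gives (ii).

\medskip

The paper has two parts. Part \ref{part1} recalls the action of $f$ on classes and valuations (Section \ref{classes}) and proves a local lemma on invariant valuations (Section \ref{local}). In Part \ref{part2} we construct the boundary (Section \ref{curves}), treat trees and cycles (Sections \ref{tree} and \ref{cycle}), and prove the two theorems (Sections \ref{proofmain} and \ref{proofaffine}).

\part{Preliminaries}\label{part1}

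From now on $\la=\la_1>1$ and $\la_2=\la^2$. A \emph{model} is a smooth projective surface with a birational morphism to $X$.

\section{Classes and valuations}\label{classes}

\subsection{The Picard--Manin space}
References for this subsection are \cite{BFJ,Ca}. A \emph{Cartier class} is a real numerical class on some model, identified with its pullbacks. Let $\sL$ be the $L^2$-completion of the space of Cartier classes. Its elements are the sums
$$\gamma=\gamma_X-\sum_p\gamma_pE_p,\qquad \sum_p\gamma_p^2<\infty.$$
Here $p$ runs over the points of $X$ and the infinitely near points, and $E_p$ is the total transform of the exceptional curve of $p$. The intersection form has signature $(1,\infty)$.

We write $\gamma_Y$ for the projection of $\gamma$ to the classes on a model $Y$. The \emph{component} of $\gamma$ over a point $q\in Y$ is the part of the sum indexed by $q$ and the points infinitely near to $q$. The class $\gamma$ is \emph{nef} if every $\gamma_Y$ is nef. In that case all $\gamma_p$ are nonnegative.

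The operators $f^*$ and $f_*$ on $\sL$ are adjoint and preserve nef classes. The operator $T=f^*/\la$ preserves the intersection form. Suppose that $T$ acts on a closed nondegenerate subspace of signature $(1,\infty)$, or on a negative definite subquotient, and let $S$ be its adjoint there. Then $ST$ is the identity, and $TS$ is an orthogonal projection with negative definite kernel. Hence
\begin{equation}\label{adjoint}
(S\gamma)^2\ge\gamma^2,\qquad\text{and}\qquad S\gamma=\gamma\iff T\gamma=\gamma .
\end{equation}

\begin{lem}\label{theta}
We have $\deg f^n=O(\la^n)$ if and only if an iterate of $T$ fixes a class of positive square. In this case the averages $\frac1n\sum_{i<n}T^i$ converge strongly to an operator $\Pi$ which is self-adjoint for the intersection form. If $Z$ is nef and $Z^2>0$, then $\theta=\Pi Z$ is nef, $\theta^2>0$, and $f^*\theta=f_*\theta=\la\theta$.
\end{lem}

\begin{proof}
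If $T^k$ fixes a class $\gamma$ of positive square, it preserves the Hilbert norm $\|x\|^2=2(x\cdot\gamma)^2/\gamma^2-x^2$. So the classes $T^nH$ are bounded.

Conversely, suppose that $\deg f^n=O(\la^n)$. Then the classes $T^nZ$ are bounded. Their averages have square at least $Z^2$ by the Hodge index theorem. A weak limit of the averages is therefore a fixed nef class of positive square. Thus $T$ is an isometry for the associated Hilbert norm, and the mean ergodic theorem applies. The equality $f_*\theta=\la\theta$ follows from \eqref{adjoint}.
\end{proof}

\subsection{Prime divisors}
A \emph{prime divisor} is an irreducible curve $E$ on some model, identified with the valuation $\ord_E$. It is \emph{exceptional} if it is not a curve of $X$. For a valuation $v$, put $f_*v(\varphi)=v(\varphi\circ f)$.

The map $f$ acts on prime divisors by $f_*\ord_E=r_E\ord_{f(E)}$. Let $\delta_E$ be the degree of $E\to f(E)$. Then
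\begin{equation}\label{degree}
\sum_{f(F)=E}r_F\delta_F=\la^2 .
\end{equation}
Only finitely many curves of $X$ have exceptional image. A set $\sC$ of prime divisors is \emph{totally invariant} if $f^{-1}(\sC)=\sC$.

Let $A(E)$ be the log discrepancy of $E$ over $X$. It equals $1$ for curves of $X$ and is at least $2$ otherwise. The log canonical threshold of a curve at a point is at least the inverse of its multiplicity. Hence, for every effective divisor $G$ on $X$,
\begin{equation}\label{izumi}
\ord_E(G)\le A(E)\,(G\cdot H).
\end{equation}

\subsection{Valuations over a curve}
We follow \cite{FJ04} and \cite{Ab}. Let $D\subset X$ be a curve with simple normal crossings. Denote by $\sD$ the space of real divisors on models that are supported over $D$, identified with their pullbacks.

A valuation $v$ centered in $D$ defines a linear form $G\mapsto v(G)$ on $\sD$, and this form determines $v$. We allow semivaluations associated with curves other than the components of $D$. Fix an effective divisor $Z$ with support $D$. The set of $v$ with $v(Z)=1$ is compact for pointwise convergence on $\sD$.

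Let $p_1,p_2,\dots$ be the successive centers of $v$ that are closed points, and put $m_i(v)=v(E_{p_i})$. If a class $\gamma$ satisfies $(\gamma\cdot G)=v(G)$ for all $G\in\sD$, then its component over $p_1$ is $-\sum m_i(v)E_{p_i}$. If $v$ is not divisorial and $\sum m_i(v)^2<\infty$, then $v$ is irrational or infinitely singular.

\section{Invariant valuations}\label{local}

Let $v$ be irrational or infinitely singular, with $\sum m_i(v)^2<\infty$. Replace $X$ by a model on which the center $p=p_1$ of $v$ has the following form. For a valuation $w$ centered at $p$, put $\psi(w)=\sum m_i(v)\,w(E_{p_i})$.

If $v$ is irrational, it is monomial at $p$, with rationally independent weights $\sigma=(s,t)$. For the monomial valuation $w$ of weights $\sigma'=(s',t')$ we have
\begin{equation}\label{kink}
\psi(w)=\min(st',ts')=\tfrac12(st'+ts')-\tfrac12|\det(\sigma,\sigma')|.
\end{equation}
We call these $w$ the \emph{segment} of $v$.

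If $v$ is infinitely singular, then $p$ lies on a single exceptional curve $E_0$, and we normalize by $w(E_0)=v(E_0)$. The \emph{segment} of $v$ consists of the valuations $w\le v$ in the valuative tree at $p$. On it $\psi$ is proportional to the relative skewness, so it is continuous, bounded and strictly increasing.

\begin{lem}\label{nearby}
Suppose that $f_*v=\la v$. Suppose also that there is $\gamma\in\sL$ whose component over $p$ is $-\sum m_i(v)E_{p_i}$, and such that $T\gamma-\gamma$ is Cartier. Then $f^2_*w=\la^2w$ for all $w$ near $v$ in the segment of $v$.
\end{lem}

\begin{proof}
Take a model $X'$ on which $T\gamma-\gamma$ is defined and such that $f\colon X'\to X$ is a morphism. Let $p'$ be the center of $v$ on $X'$; it maps to $p$. The classes $f^*\gamma$ and $\la\gamma$ have the same component over $p'$. Hence there is a divisor $G$ on $X'$ such that
\begin{equation}\label{potential}
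\psi(f_*w)-\la\psi(w)=w(G)
\end{equation}
for all divisorial $w$ centered at $p'$. By continuity, this holds near $v$ in the segment. After further blow-ups, all the divisors involved are supported near $p'$ on the exceptional curves through $p'$.

Suppose that $v$ is irrational. The pullbacks of the coordinates at $p$ are monomials times units at $p'$. So $f_*$ acts on weights near $\sigma$ by a rational matrix $M$, with $M\sigma=\la\sigma$. The right side of \eqref{potential} is linear in $\sigma'$. Thus \eqref{kink} gives $|\det(\sigma,M\sigma')|=\la|\det(\sigma,\sigma')|$, that is, $|\det M|=\la^2$. The eigenvalues of $M$ are therefore $\la$ and $\pm\la$. A nontrivial Jordan block would have a rational eigenline, which is impossible. Hence $M^2=\la^2$.

Suppose that $v$ is infinitely singular. We may assume that $p'$ lies on a single exceptional curve $F$. For $w<v$ near $v$, we have $w(F)=v(F)$ and $w\le v$ on the local ring of $p'$. So $w'=f_*w/\la$ is normalized and lies in the segment of $v$. By \eqref{potential}, the difference $\psi(w')-\psi(w)$ is constant. It tends to $0$ as $w\to v$. Since $\psi$ is injective on the segment, $w'=w$.
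\end{proof}

\part{Regularization}\label{part2}

Until the end of Section \ref{proofmain}, we assume that $\deg f^n=O(\la^n)$ and put $\theta=\Pi H$.

\section{Totally invariant curves}\label{curves}

For a prime divisor $E$, the numbers $(\theta_Y\cdot E)$ decrease as the model $Y$ containing $E$ grows. Let $t(E)\ge0$ be their infimum.

\begin{lem}\label{equivariance}
We have $\la\,t(E)=\delta_E\,t(f(E))$.
\end{lem}

\begin{proof}
Put $E'=f(E)$, and let $Y$ contain $E'$. On all sufficiently high models, the nef class $f^*\theta_Y$ has degree $\delta_E(\theta_Y\cdot E')$ on $E$. So its projection to any model containing $E$ has degree at least $\delta_Et(E')$ on $E$. Letting $\theta_Y$ tend to $\theta$, we get $\la t(E)\ge\delta_Et(E')$.

On the other hand, $\la(\theta_Y\cdot E')=(\theta\cdot f^*E')\ge\sum_{f(F)=E'}r_Ft(F)$. Together with \eqref{degree}, this gives
$$\la t(E')\ge\sum r_Ft(F)\ge\la^{-1}\sum r_F\delta_F\,t(E')=\la t(E').$$
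So all these inequalities are equalities.
\end{proof}

Call $A(E)t(E)$ the \emph{weight} of $E$.

\begin{lem}\label{summable}
The total weight of the exceptional prime divisors is finite. Moreover, $t(C)>0$ for all but finitely many curves $C\subset X$.
\end{lem}

\begin{proof}
Let $Y$ be a model, and resolve $f^n\colon X\dashrightarrow Y$ on a model $Y'$. The divisor $K_{Y'}-f^{n*}K_Y$ is effective, so $(f^{n*}K_Y\cdot H)\le(K_X\cdot H)$. Dividing by $\la^n$ and averaging, we obtain
$$(\theta\cdot K_Y)=(H\cdot\Pi K_Y)\le0.$$
Now $K_Y-K_X$ equals $\sum(A(E)-1)E$, summed over the exceptional curves of $Y$. It also equals $\sum E_p$, summed over the points blown up in $Y$. Since $Y$ is arbitrary, both $\sum(A(E)-1)t(E)$ and $\sum\theta_p$ are at most $-(\theta\cdot K_X)$. This proves the first claim.

Fix $0<c<\theta^2/(2(\theta\cdot H))$. Choose $Y$ so that the sum of the $\theta_p$ over the points not blown up in $Y$ is less than $c$. By Siu's criterion \cite[Theorem 2.2.15]{La}, the class $\theta_Y-cH$ is big. So $(\theta_Y\cdot C)\ge c(H\cdot C)$ for the strict transforms of all but finitely many curves $C$. All multiplicities of $C$ are at most $(H\cdot C)$. Hence $t(C)>0$ for these curves.
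\end{proof}

\begin{lem}\label{nodecay}
Let $E$ be a prime divisor. There is $c>0$ such that the following hold for all $n\ge0$.
\begin{enumerate}
\item[(a)] The total weight of $f^{-n}(E)$ is at least $c\,t(E)$.
\item[(b)] The degree of $E\to f^n(E)$ is at most $c^{-1}\la^nA(f^n(E))$. Consequently the weight of $f^n(E)$ is at least $c\,t(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose a rational function $\varphi$ with $\ord_E\varphi>0$. The divisor of zeros of $\varphi\circ f^n$ on $X$ has degree $O(\la^n)$. Let $F\in f^{-n}(E)$, and denote by $r_F$ and $\delta_F$ its invariants for $f^n$. By \eqref{izumi},
$$r_F\le\ord_F(\varphi\circ f^n)\le c^{-1}\la^nA(F).$$
By Lemma \ref{equivariance} and \eqref{degree},
$$\sum_FA(F)t(F)\ge c\la^{-2n}\sum_Fr_F\delta_F\,t(E)=c\,t(E).$$

(b) Put $E_n=f^n(E)$ and $m=2H^2A(E_n)$. By \eqref{izumi}, $\ord_{E_n}$ takes at most $mH^2A(E_n)+1$ values on the nonzero sections of $mH$. This is less than $(m+1)(m+2)/2$, which is at most $h^0(mH)$. So some graded piece of the filtration by $\ord_{E_n}$ has dimension at least two. This gives a quotient $\varphi$ of two sections of $mH$ that is nonconstant on $E_n$.

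The pencil defined by $\varphi\circ f^n$ is a nef class whose degree with respect to $H$ is $m\deg f^n$. On a fixed model containing $E$, the class $kH-E$ is big for some $k$. Hence $\varphi\circ f^n$ has degree at most $km\deg f^n$ on $E$. This bounds the degree of $E\to E_n$. The last assertion follows from Lemma \ref{equivariance}.
\end{proof}

\begin{defi}
A \emph{boundary} for $f$ is a curve $N$ with simple normal crossings on a model, possibly empty, such that the set $\sC$ of curves of that model not contained in $N$ is totally invariant.
\end{defi}

We may blow up points, provided that we add the exceptional curves to $N$. We keep the letter $X$ for the model.

\begin{pro}\label{boundary}
The map $f$ has a boundary.
\end{pro}

\begin{proof}
Let $\sC$ be the union of the forward orbits of the curves $C\subset X$ with $t(C)>0$. By Lemma \ref{equivariance}, $t$ is positive on $\sC$ and on its iterated preimages.

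An exceptional member of $\sC$ lies in the orbit of one of the finitely many curves of $\sC$ contracted by $f$. Each of these orbits contains only finitely many exceptional divisors, by Lemmas \ref{summable} and \ref{nodecay}(b). So $\sC$ has finitely many exceptional members.

Suppose that $E\notin\sC$ and $f(E)\in\sC$. Then $E$ is not periodic, so the sets $f^{-n}(E)$ are pairwise disjoint. They do not meet $\sC$, so they consist of exceptional divisors. By Lemma \ref{nodecay}(a), their weights are bounded below by a positive constant. This contradicts Lemma \ref{summable}. Hence $\sC$ is totally invariant.

Take a model containing all members of $\sC$. By Lemma \ref{summable}, only finitely many of its curves lie outside $\sC$. After further blow-ups, their union has simple normal crossings.
\end{proof}

Call a curve \emph{definite} if its intersection matrix is negative definite. By the Perron--Frobenius theorem, a connected curve $D$ that is not definite is the support of an effective nef divisor $Z$. Either $Z^2>0$, and we call $D$ \emph{big}; or $D$ is \emph{semidefinite}, and $Z$ spans the kernel of its intersection matrix. By the Hodge index theorem, a curve disjoint from a big curve is definite.

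\begin{lem}\label{permute}
Let $D_1,\dots,D_m$ be the nondefinite connected components of a boundary $N$. There is a permutation $\tau$ such that a prime divisor $F$ lies over $D_i$ if and only if $f(F)$ lies over $D_{\tau(i)}$.
\end{lem}

\begin{proof}
Let $Z_j$ be effective and nef with support $D_j$, and let $f\colon X'\to X$ resolve $f$. The divisor $f^*Z_j$ is effective and nef, and it contains no member of $\sC$. So each connected component $\Sigma$ of its support is nondefinite, and is contained in the preimage $D_i'\subset X'$ of some $D_i$.

If $\Sigma\ne D_i'$, some component $F$ of $D_i'$ meets $\Sigma$ without being contained in it. Then $(f^*Z_j\cdot F)>0$. So $f(F)$ is a curve meeting $D_j$ and not contained in $D_j$. Thus $f(F)\in\sC$ while $F\notin\sC$, which is absurd.

The sets $f^{-1}(D_j)$ are therefore disjoint nonempty unions of the curves $D_i'$. The lemma follows.
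\end{proof}

\section{The case of a tree}\label{tree}

The goal of this section is the following statement.

\begin{pro}\label{protree}
Let $N$ be a boundary such that the dual graph of every nondefinite connected component is a tree. After blowing up points of these components, we can remove from them a totally invariant finite set of irreducible components so that the remaining boundary is definite.
\end{pro}

Let $D$ be a nondefinite connected component of $N$. In the next three lemmas, we replace $f$ by an iterate for which $\tau$ is the identity. Then $f^*\sD\subset\sD$.

Let $u$ be a prime divisor over $D$. On a model containing $u$, the \emph{branches} of $u$ are the connected components of the union of the other curves over $D$. Call $u$ \emph{central} if all its branches are definite. This does not depend on the model. If $D$ is semidefinite, every $u$ is central.

\begin{lem}\label{orient}
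If $D$ is big, some prime divisor over $D$ is central or has two nondefinite branches.
\end{lem}

\begin{proof}
We may assume that each component of $D$ has exactly one nondefinite branch. Since the dual graph is a finite tree, there are adjacent components $E$ and $F$, each lying in the nondefinite branch of the other.

Let $a$ be the maximum of $G^2$ over the divisors $G=E+G'$ with $G'$ supported on the definite branches of $E$. Define $b$ in the same way for $F$. Then $a,b\ge0$. The two maximizing divisors have intersection number $1$, so $ab\le1$ by the Hodge index theorem.

Let $u$ be the monomial divisor at $E\cap F$ with $\ord_u(E)/\ord_u(F)=q$, where $q$ is a positive rational number. For the branches of $u$ containing $E$ and $F$, the corresponding maxima are $a-q$ and $b-1/q$. If $ab<1$, choose $a<q<1/b$; then $u$ is central. If $ab=1$, choose $q=a$; then both branches are nondefinite.
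\end{proof}

\begin{lem}\label{twobranches}
If $u$ has two nondefinite branches, then $u$ is totally invariant and none of its branches is big.
\end{lem}

\begin{proof}
The two branches support disjoint effective nef divisors $Z_1$ and $Z_2$. By the Hodge index theorem, no branch is big, and we may assume that $Z_1\equiv Z_2$. Note that $u$ is the only prime divisor over $D$ with $(Z_1\cdot u)>0$.

Let $G\in\sD$ be numerically trivial. From $(Z_1\cdot G)=0$ we see that $u$ does not occur in $G$. So $G$ is a combination of kernel vectors of semidefinite branches. In particular, its positive part is numerically proportional to $Z_1$.

Apply this to $G=f^*Z_1-f^*Z_2$, whose positive part is $f^*Z_1$. We get $f^*Z_1\equiv cZ_1$ with $c>0$. If $f(F)=u$, then $F$ lies over $D$ and $(f^*Z_1\cdot F)>0$. Hence $F=u$.
\end{proof}

\begin{lem}\label{central}
If there is a central divisor over $D$, then there is one that is totally invariant under $f^2$.
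\end{lem}

\begin{proof}
Let $\sT$ be the set of valuations of central divisors, up to scaling, and let $\bar\sD$ be the closure of $\sD$ in $\sL$.

\smallskip
\emph{Step 1: a metric on $\sT$.} We attach to each valuation $x\in\sT$ a class $\gamma_x$ with $(\gamma_x\cdot G)=x(G)$ for all $G\in\sD$. We then define a distance $d$ with the following properties:
\begin{itemize}
\item the path between two points of $\sT$ in the dual tree of any model lies in $\sT$, and $d$ is additive along it;
\item such a path can be subdivided arbitrarily finely by blowing up corners;
\item $f$ maps $\sT$ to itself, does not increase $d$, and has bounded orbits.
\end{itemize}

Suppose first that $D$ is semidefinite. Then $f^*Z\in\sD$ has square zero, so it is a multiple of $Z$. Pairing with $\theta$ gives $f^*Z=\la Z$. Normalize $(\theta\cdot Z)=1$ and $x(Z)=1$. In the Hilbert space $\bar\sD/\R Z$, there is a unique $\xi_x$ with $(\xi_x\cdot G)=x(G)-(\theta\cdot G)$ for all $G\in\sD$. Put $\gamma_x=\theta+\xi_x$, defined modulo $Z$, and $d(x,y)=-(\xi_x-\xi_y)^2$.

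Write $Z=\sum z_FF$ on a model. For $G=\sum g_Fz_FF$ we have
$$G^2=-\sum z_Fz_{F'}(g_F-g_{F'})^2,$$
the sum running over the edges of the dual tree. It follows that $d(x,y)$ is the sum of the numbers $1/(z_Fz_{F'})$ over the edges from $x$ to $y$. This gives the first two properties. The third follows from \eqref{adjoint}, since $S\xi_x=\xi_{f_*x/\la}$.

Suppose now that $D$ is big. The existence of a central divisor shows that the form on $\sD$ is nondegenerate. So each divisorial valuation $x$ over $D$ is represented by a unique $\gamma_x\in\sD$. It is central if and only if $\gamma_x^2>0$, and then all coefficients of $\gamma_x$ are positive. Put
$$d(x,y)=\log\frac{(\gamma_x\cdot\gamma_y)^2}{\gamma_x^2\,\gamma_y^2}.$$
This is an increasing function of the distance in the hyperbolic space of $\bar\sD$. The adjoint $S$ of $T$ on $\bar\sD$ satisfies $S\gamma_x=\gamma_{f_*x/\la}$. It acts on hyperbolic space as a nearest-point projection followed by an isometry, and it fixes $\Pi Z$. This gives the third property.

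For the first two, normalize $\gamma_x^2=(\gamma_x\cdot\gamma_y)=1$, and put $a=\gamma_y^2$. On a model containing $x$ and $y$, let $\phi(F)$ be the ratio of the coefficients of $F$ in $\gamma_y$ and in $\gamma_x$. Both divisors are orthogonal to every $F\ne x,y$. So at such an $F$, the value $\phi(F)$ is a weighted average of the neighboring values. Thus $\phi$ decreases from $1$ to $a$ along the path from $x$ to $y$, and is constant on the subtrees attached to this path.

Let $u$ lie on the path, and put $c=\phi(u)$. The coefficientwise maximum of $\gamma_y$ and $c\gamma_x$ is orthogonal to every $F\ne u$. So it equals $\gamma_u$, for a suitable scaling of $u$. One reads off
$$(\gamma_u\cdot\gamma_x)=1,\qquad\gamma_u^2=c,\qquad(\gamma_u\cdot\gamma_y)=c.$$
Hence $u\in\sT$, $d(x,u)=\log(1/c)$ and $d(u,y)=\log(c/a)$. The first property follows. So does the second, because the values of $\phi$ on monomial divisors are dense in $[a,1]$.

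\smallskip
\emph{Step 2: a fixed valuation.} We use an asymptotic center, as in \cite{Ed}. Fix $x_0\in\sT$, and put
$$\rho(x)=\limsup_n d(x,f^n(x_0)).$$
Then $\rho(f(x))\le\rho(x)$. If $z$ lies on the path from $x$ to $y$, within $\varepsilon$ of its midpoint, then
$$\rho(z)\le\max(\rho(x),\rho(y))-\tfrac12d(x,y)+\varepsilon .$$
So a minimizing sequence $(x_k)$ for $\rho$ is Cauchy, and $d(x_k,f(x_k))\to0$.

The normalized classes $\gamma_{x_k}$ converge to a class $\gamma$, which has positive square if $D$ is big. By compactness, a subsequence of $(x_k)$ converges to a valuation $v$ with $(\gamma\cdot G)=v(G)$ for $G\in\sD$. The valuation $f_*v$ is proportional to $v$. Evaluating on $Z$ in the semidefinite case, and pairing with $\Pi Z$ in the big case, shows that $f_*v=\la v$. By \eqref{adjoint}, $T\gamma=\gamma$, modulo $Z$ in the semidefinite case.

If $v$ is divisorial, put $w=v$. Otherwise Lemma \ref{nearby} gives divisorial valuations $w$ in the segment of $v$, arbitrarily near $v$, with $f^2_*w=\la^2w$. In the big case $\gamma_w^2$ tends to $\gamma^2>0$ as $w\to v$. So in all cases we find $w\in\sT$ with $f^2_*w=\la^2w$.

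\smallskip
\emph{Step 3: total invariance.} By \eqref{adjoint}, $T^2\gamma_w=\gamma_w$, again modulo $Z$ in the semidefinite case. Assume that the divisor of $w$ is a component of $D$, and resolve $f^2$ on a model $X'$. Let $F\subset X'$ be a curve mapped onto this divisor. It lies over $D$ by Lemma \ref{permute}.

The class $\gamma_w$ has no component over the points of $D$. So the projection formula gives $(f^{2*}\gamma_w\cdot F)>0$. The left side equals $\la^2w(F)$. Hence $F$ is the divisor of $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{protree}]
If a prime divisor is totally invariant under an iterate of $f$, then its orbit is a finite set that is totally invariant under $f$. Removing such an orbit from $N$ leaves a boundary.

Suppose that $N$ has a big component. It is then the only nondefinite one. By Lemmas \ref{orient}, \ref{twobranches} and \ref{central}, we can remove an orbit so that no big component remains. All nondefinite components are now semidefinite trees. Lemma \ref{central} allows us to remove at least one curve from each of them. The result is definite.
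\end{proof}

\section{The case of a cycle}\label{cycle}

Let $N$ be a boundary, and let $D$ be the union of its nondefinite connected components. Let $U$ be the normal analytic surface obtained from $X\setminus D$ by contracting the definite ones, which is possible by Grauert's theorem.

The compact or algebraic curves of $U$ are exactly the members of $\sC$. So $f$ contracts none of them, and maps no exceptional divisor over $U$ onto one of them. Together with Lemma \ref{permute}, this shows that $f$ induces a finite holomorphic self-map of $U$.

\begin{pro}\label{procycle}
If the dual graph of $D$ contains a cycle, then $U$ is a finite quotient of $\G_m^2$, and $f$ lifts to a monomial map.
\end{pro}

\begin{proof}
\emph{Step 1: an invariant form.} By Lemma \ref{permute}, $f^*$ acts injectively on each space $V_m=H^0(X,m(K_X+D))$.

Suppose that $\dim V_m\ge2$. Then $V_m$ contains an invariant plane. This plane defines a pencil whose nef class $M$ satisfies $f^*M=M$. But $(f^*M\cdot\theta)=\la(M\cdot\theta)$ and $(M\cdot\theta)>0$, a contradiction. So $\dim V_m\le1$ for all $m$.

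By \cite{De}, the weight four quotient of $H^2(X\setminus D)$ is the first homology of the dual graph of $D$, and $V_1$ surjects onto it by double residues. Hence $V_1=\C\omega$, where $\omega$ has poles along two intersecting components of $D$. We have $f^*\omega=c\omega$ for some $c\ne0$.

Let $B\ge0$ be the divisor of $\omega$ on $U$, and let $R$ be the ramification divisor of $f\colon U\to U$. Then $f^*B+R=B$. If $B\ne0$, the components of $B$ are permuted, and one of them, say $C$, satisfies $f^{k*}C=C$ for some $k\ge1$. Then $f^{kn}$ has degree $\la^{2kn}$ on $C$, contradicting Lemma \ref{nodecay}(b). So $B=R=0$.

The form $\omega$ thus generates the canonical sheaf of $U$ and is regular on a resolution. Hence $U$ has only Du Val singularities. In particular it is algebraic, by Artin's contraction criterion.

\smallskip
\emph{Step 2: a smooth cover.} Let $G_p$ be the local fundamental group of a singular point $p$. The orbifold Euler number $\chi(U_{\rm reg})+\sum_p1/|G_p|$ is multiplicative under finite covers that are unramified in codimension one. Since $f$ is such a cover of degree $\la^2>1$, this number is zero.

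A singular point $p$ has at least $\la^{2n}/|G_p|$ preimages under $f^n$. For large $n$, one of them is smooth. So the Galois closure $W\to U$ of $f^n$ is smooth and unramified in codimension one, and $\chi(W)=0$.

\smallskip
\emph{Step 3: $W$ is a torus.} Let $(Y,\Delta)$ be a simple normal crossing completion of $W$. The pullback of $\omega$ shows that $K_Y+\Delta$ is linearly equivalent to an effective divisor $P$ supported on $\Delta$. Some two intersecting components of $\Delta$ do not occur in $P$. The Iitaka dimension of $K_Y+\Delta$ equals that of $K_X+D$, which is zero.

Run the minimal model program for $(Y,\Delta)$ \cite{KM}. It contracts only components of $P$, and by abundance \cite{Fu} it contracts all of them. We obtain a dlt pair $(\bar Y,\bar\Delta)$ with $K_{\bar Y}+\bar\Delta\sim0$. No connected component of $\Delta$ is definite, so none is entirely contracted. Hence $\bar Y\setminus\bar\Delta=W$.

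Since $K_{\bar Y}+\bar\Delta$ is Cartier, $\bar Y$ is smooth along $\bar\Delta$. The anticanonical curve $\bar\Delta$ has a node, so by adjunction it contains a cycle of rational curves. Such a cycle cannot lie in a fiber of a ruling. So $\bar Y$ is rational, and $\bar\Delta$ is connected and equal to this cycle.

Let $r$ be the number of components of $\bar\Delta$. Noether's formula gives $\chi(W)=12-\bar\Delta^2-r$. This number vanishes only for toric pairs \cite[Section 2]{Fr}. Hence $W\simeq\G_m^2$.

\smallskip
\emph{Step 4: lifting $f$.} The group $\Gamma=\pi_1(U_{\rm reg})$ contains $\pi_1(W)=\Z^2$ as a normal subgroup of finite index $e$. The subgroup generated by all $e$-th powers in $\Gamma$ lies between $e\Z^2$ and $\Z^2$, and every endomorphism of $\Gamma$ preserves it. The corresponding Galois cover of $U$ is again a torus. The map $f$ lifts to it outside a finite set, and hence everywhere. Finally, every self-morphism of $\G_m^2$ is monomial.
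\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

By Proposition \ref{boundary}, $f$ has a boundary $N$. If a nondefinite component of $N$ contains a cycle, Proposition \ref{procycle} gives (ii). Otherwise we may assume that $N$ is definite, by Proposition \ref{protree}.

Contracting $N$ gives a compact normal Moishezon surface $\bar X$. As at the start of Section \ref{cycle}, $f$ induces a finite holomorphic self-map of $\bar X$, of degree $\la^2>1$. Nakayama proved that a normal Moishezon surface with a nonisomorphic surjective endomorphism is projective \cite{Na}. So $\bar X$ is projective.

The operator $T$ acts on $N^1(\bar X)$ as an isometry that preserves the ample cone and has bounded orbits. It therefore generates a relatively compact group. Averaging over the closure of this group gives an ample real class $L$ with $f^*L=\la L$. Since $\la^2$ is an integer, the $\la^2$-eigenspace of $f^{2*}$ is rational, so it contains an ample integral class. By \cite[Lemma 2.3]{NZ}, $f^2$ is polarized. \qed

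\section{Proof of Theorem \ref{affine}}\label{proofaffine}

Let $X$ be a smooth projective surface containing a resolution of $U$, whose complement $D$ has simple normal crossings. The curve $D$ is connected. By \cite{Go}, we may assume that it is the support of an effective nef and big divisor $Z$. Let $E_1,\dots,E_s$ be the components of $D$. Since $f$ is regular on $U$, we have $f^*\sD\subset\sD$.

\subsection{The case $\deg f^n=O(\la^n)$}
We need the following lemma, whose proof is given below.

\begin{lem}\label{finite}
The morphism $f\colon U\to U$ is finite.
\end{lem}

By this lemma, the set of curves of $U$ is totally invariant. So the union of $D$ and the exceptional curves of the resolution is a boundary, and $D$ is its only nondefinite component. If $D$ contains a cycle, Proposition \ref{procycle} gives (3). Otherwise Proposition \ref{protree} and Section \ref{proofmain} extend $f$ to a normal projective surface $\bar X\supset U$.

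It remains to examine the singularities along $\bar D=\bar X\setminus U$. We adapt an argument from \cite{Wa,Fa10}. Let $\bar A(v)$ be the log discrepancy of a divisorial valuation $v$ centered in $\bar D$, for the pair $(\bar X,\bar D)$ and with Mumford's pullback. On a log resolution one sees that $\bar A(v)\ge-Cv(\bar D)$ for some constant $C$. Since $\bar D$ is totally invariant, the logarithmic ramification formula gives $\bar A(f_*v)\ge\bar A(v)$. By \eqref{degree} and Lemma \ref{nodecay}(b), we have $f^{k*}\bar D\ge2\bar D$ for some $k$.

Suppose that $\bar A(v)<0$, and choose $v_n$ with $f^{kn}_*v_n=v$. Then $\bar A(v_n)\le\bar A(v)$ while $v_n(\bar D)\to0$, which is impossible. So the pair is log canonical along $\bar D$. By the classification in \cite[Section 4.1]{KM}, $\bar X$ has quotient singularities there. This is (2).

\begin{proof}[Proof of Lemma \ref{finite}]
Put $\theta=\Pi Z$. The divisors $T^nZ\in\sD$ are effective and nef, and they have bounded degree. By the negativity lemma, $T^nZ\le CZ$ for some constant $C$.

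For a valuation $v$, let $\eta(v)$ be the limit of the averages of $v(T^nZ)$ along a fixed nonprincipal ultrafilter. Then $\eta(f_*v)=\la\eta(v)$, and $\eta(v)=0$ unless $v$ is centered in $D$. Write $\eta(F)$ for $\eta(\ord_F)$. On a model $Y$, the divisor $\eta_Y=\sum\eta(F)F$ represents the nef class $\theta_Y$, and $\eta(v)\le v(\eta_Y)$.

It suffices to show that $\eta(F)>0$ for every prime divisor $F$ over $D$. Indeed, $f$ then maps every such divisor over $D$, so it is proper.

Suppose not. Then some model has adjacent components with $\eta(F)=0<\eta(F')$. Blow up their intersection. The new curve $F''$ satisfies $\eta(F'')\le\eta(F')$, and its coefficient in $Z$ is the sum of those of $F$ and $F'$. Replace $F$ by $F''$ if $\eta(F'')=0$, and replace $F'$ by $F''$ otherwise. Repeat this operation. Each replacement of $F$ lowers $(\eta_Y\cdot F')$ by $\eta(F')$. As $\eta_Y$ is nef, $F'$ is replaced infinitely often. Hence $\eta(F')/\ord_{F'}(Z)$ tends to $0$.

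Given $c>0$, we stop when this ratio is less than $c$. We then blow up the other corners on $F$ until all neighbors of $F$ have ratio less than $c$. We now have
$$(\theta\cdot F)\ge\eta(F')>0,\qquad\text{and}\qquad\eta(v)<c\,v(Z)\ \text{ for all $v$ centered on }F.$$

On the other hand, $(\theta\cdot F)=(Z\cdot\Pi F)$ is the limit of the averages of
$$\sum_k(Z\cdot E_k)\,v_{k,n}(F),\qquad\text{where }v_{k,n}=\la^{-n}f^n_*\ord_{E_k}.$$
If $\eta(E_k)>0$, then $\eta(v_{k,n})=\eta(E_k)$ and $v_{k,n}(Z)$ is bounded. So $v_{k,n}$ is never centered on $F$, provided that $c$ was chosen small enough. If $\eta(E_k)=0$, then the averages of $v_{k,n}(Z)$ tend to $0$ along the ultrafilter, and so do those of $v_{k,n}(F)$. Hence $(\theta\cdot F)=0$, a contradiction.
\end{proof}

\subsection{The case where $\deg f^n/\la^n$ is unbounded}
Suppose that $U$ has a nonconstant unit, or a completion with $\mathrm{Pic}^0\ne0$. Abboud shows in \cite{Ab} that then either every dominant endomorphism of $U$ has $\la_1=1$, or every such endomorphism preserves a fibration, or $U\simeq\G_m^2$. So (1) or (3) holds.

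We may therefore assume that no nonzero element of $\sD$ is numerically trivial. Then $\bar\sD$ is nondegenerate. Each divisorial valuation $w$ over $D$ is represented by a class $\gamma_w\in\sD$. Moreover $S\gamma_w=\gamma_{f_*w/\la}$, where the right side is $0$ if $f_*w$ is not centered in $D$.

Put $a_n=(T^nZ\cdot Z)$. Then $a_n\ge Z^2$ and $a_n^{1/n}\to1$. Let $\theta$ be a weak limit, as $t\to1^-$, of the nef classes
$$\Big(\sum t^na_n\Big)^{-1}\sum t^nT^nZ.$$
Then $\theta\in\bar\sD$ is nef, $(\theta\cdot Z)=1$ and $T\theta=\theta$.

We have $Z=\sum(Z\cdot E_k)\gamma_{E_k}$, and $(a_n)$ is unbounded. So the degrees $(S^n\gamma_{E_k}\cdot Z)$ are unbounded for some $k$. The classes $S^n\gamma_{E_k}$ have constant intersection with $\theta$, and their squares are bounded below by \eqref{adjoint}. Divide them by their degrees, and take a weak limit $\gamma$ along a subsequence on which the degrees tend to infinity. Then
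$$(\gamma\cdot Z)=1,\qquad\gamma^2\ge0,\qquad(\gamma\cdot\theta)=0.$$
By the Hodge index theorem, $\gamma=\theta$ and $\theta^2=0$. By compactness, there is a valuation $v$ with $(\theta\cdot G)=v(G)$ for all $G\in\sD$. Since $S\theta=\theta$, we have $f_*v=\la v$.

Suppose that $v$ is not divisorial. By Lemma \ref{nearby} and \eqref{adjoint}, $T^2\gamma_w=\gamma_w$ for all divisorial $w$ near $v$ in the segment of $v$. On a suitable model $Y$ we have $(\theta\cdot\gamma_w)=w(\theta_Y)-\psi(w)$. By the description of $\psi$ in Section \ref{local}, this is nonzero for some such $w$. Then $T^2$ fixes a class of positive square in the plane spanned by $\theta$ and $\gamma_w$. This contradicts Lemma \ref{theta}.

Hence we may assume that $v=\ord_E$ for a component $E$ of $D$. The class $\theta$ is then a nef $\mathbb{Q}$-divisor on $X$ with $\theta^2=0$ and $(\theta\cdot E)=1$, and $r_E=\la$. Resolve $f$ on a model $X'$. The effective divisor $K_{X'}-f^*K_X$ contains $E$ with coefficient $\la-1$. Intersecting it with $\theta=f^*\theta/\la$ gives
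$$(1-\la)(K_X\cdot\theta)\ge\la-1 .$$
So $(K_X\cdot\theta)<0$. By Riemann--Roch, $h^0(m\theta)\to\infty$ for sufficiently divisible $m$. Since $\theta$ is nef of square zero, the moving part of $|m\theta|$ defines a fibration $\pi\colon X\to B$ whose fiber class is proportional to $\theta$. The relation $f^*\theta=\la\theta$ shows that $f$ maps general fibers to fibers. This is (1). \qed

\end{document}
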